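\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]

\begin{document}

\title[Zakharov system in two dimensions]{Scattering without weights and almost optimal well-posedness for the two-dimensional Zakharov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence and scattering for the Zakharov system in two space dimensions in translation invariant spaces, without spatial weights, symmetry or angular regularity. The Schr\"odinger datum is small in $H^{\frac12+\delta,\nu}$ and the wave datum has any size in $H^{\delta,\nu}$, where $\delta>0$ and the Lebesgue exponent $\nu\ge1$ is close to $1$. These spaces are almost critical and contain data of infinite mass. We also prove local well-posedness for large data in Fourier-Lebesgue spaces arbitrarily close to the critical regularity, which lies half a derivative below the optimal Sobolev space $L^2\times H^{-\frac12}$.
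\end{abstract}

\maketitle

\section{Introduction and main results}

\noindent The Zakharov system \cite{Z} models Langmuir waves in a plasma. Its unknowns are the envelope $u:\R^{1+2}\to\mathbb C$ of the electric field and the fluctuation $n:\R^{1+2}\to\R$ of the ion density, which satisfy
\begin{equation}\label{Z0}
i\partial_tu+\Delta u=nu,\qquad \partial_t^2n-\Delta n=\Delta|u|^2 .
\end{equation}
With $D=(-\Delta)^{1/2}$ and $v=n+iD^{-1}\partial_tn$ this becomes
\begin{equation}\label{Z1}
(i\partial_t+\Delta)u=(\operatorname{Re}v)u,\qquad (i\partial_t-D)v=D|u|^2 .
\end{equation}
We put $y=(u,v)$, $S(t)y=(e^{it\Delta}u,e^{-itD}v)$ and $\cN(y,y')=((\operatorname{Re}v)u',D(u\overline{u'}))$. The Cauchy problem with data $y_0=(u_0,v_0)$ is then
\begin{equation}\label{IE}
y(t)=S(t)y_0-i\int_0^tS(t-t')\cN(y,y)(t')\,dt' .
\end{equation}

Regularity will be measured in the Fourier-Lebesgue spaces $\widehat H^{k,r}$, with norm $\|\la\xi\ra^k\widehat f\|_{L^{r'}}$, and in the Bessel potential spaces $H^{k,r}=\la D\ra^{-k}L^r$. The dilation $(u,v)\mapsto(\lambda^{3/2}u,\lambda^2v)(\lambda^2t,\lambda x)$ changes only the coefficient of the lower order term $Dv$ in \eqref{Z1}. As in Ginibre, Tsutsumi and Velo \cite{GTV}, this singles out the critical exponents
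$$k_c=\frac2r-\frac32,\qquad l_c=\frac2r-2$$
for data in $\widehat H^{k,r}\times\widehat H^{l,r}$ or $H^{k,r}\times H^{l,r}$. They are $(-\frac12,-1)$ for $r=2$ and $(\frac12,0)$ for $r=1$.

For $r=2$ local well-posedness in the energy space $H^1\times L^2$ is due to Bourgain and Colliander \cite{BC}, and in $H^{1/2}\times L^2$ to \cite{GTV}. Bejenaru, Herr, Holmer and Tataru \cite{BHHT} reached $L^2\times H^{-1/2}$. They also showed that the flow map is not $C^2$ if $l<-\frac12$ or $2k-l<\frac12$. Sanwal \cite{Sa} obtained the whole admissible region of Sobolev exponents up to its boundary. So in the plane the Sobolev theory stops half a derivative above the critical point, whereas no such gap is left in higher dimensions \cite{BH,CHN}.

Finite energy solutions are global if their mass is below that of the ground state \cite{BC,GM}, but the conservation laws do not describe their asymptotic behaviour. In dimensions $d\ge4$ small solutions scatter in Sobolev spaces \cite{BGHN,CHN}, and by \cite{CHN} only the Schr\"odinger part has to be small. For $d=3$ scattering was proved by Guo and Nakanishi \cite{GN} for radial data, by Guo, Lee, Nakanishi and Wang \cite{GLNW} for data with angular regularity, and by Hani, Pusateri and Shatah \cite{HPS} in weighted spaces. For $d=2$ Ginibre and Velo \cite{GV} constructed wave operators for asymptotic states with vanishing wave part. Candy and Nakanishi \cite{CN} recently pointed out that small data scattering is open in every translation invariant space for $d=3$, and in every function space for $d\le2$.

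We solve the scattering problem for $d=2$ in translation invariant spaces, and we do so at almost critical regularity. The same estimates close the gap in the local theory as $r\to1$.

The two linear flows decay only like $t^{-1}$ and $t^{-1/2}$, the resonance function vanishes on a hypersurface, and without weights one cannot integrate by parts in frequency. Our proof rests on three facts. First, for $r$ near $1$ the bilinear estimates hold on time intervals of length $T$ with the loss of only a power of $\log T$. Second, they gain a power of $T$ if one factor was emitted at a much earlier time by a source in $L^1$, wherever that source is located. Third, a quadratic source with bounded frequencies lies in $L^1$ by the Cauchy-Schwarz inequality. The logarithmic loss therefore affects only the recently generated part of the solution, which is small enough to absorb it. Behind the first two facts are three generalized Radon transforms attached to the resonant set, all of which have nonzero rotational curvature in the sense of Phong and Stein \cite{PS}.

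Fourier restriction spaces built on $L^{r'}$ were introduced by Gr\"unrock \cite{G}, who used them in \cite{G1} to approach the scaling exponent for quadratic wave equations. Pecher \cite{P} applied them to the local theory of \eqref{Z0} on the line. Measuring the regularity of $u$ by its temporal frequency is an idea of Candy, Herr and Nakanishi \cite{CHN}, see also \cite{Sa}. We use a variant based on the distance to the light cone.

Our notation is as follows. The Fourier transforms in space and in space-time are $\widehat f$ and $\widetilde f$. We write $p=r'$ and always assume $5<p<\infty$ and
\begin{equation}\label{A}
l>0,\qquad 2k-l>1,\qquad 0<k-l<1 .
\end{equation}
The corner of this region is $(\frac12,0)$. For $R\ge2$ let $P_R$ be a standard smooth Fourier multiplier whose symbol $\phi_R$ equals $1$ for $\frac1R\le|\xi|\le R$ and is supported in $\frac1{2R}\le|\xi|\le2R$. Let $\omega(\xi)=\min(1,|\xi|)$ and
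$$\|y\|_Z=\|\omega^{3/5}\la\xi\ra^k\widehat u\|_{L^p}+\|\omega^{1/3}\la\xi\ra^l\widehat v\|_{L^p}.$$
The group $S(t)$ is isometric on $Z$, and by H\"older's inequality
\begin{equation}\label{emb}
\widehat H^{k,r}\times\widehat H^{l,r}\subset Z\subset H^{k-1}\times H^{l-1}.
\end{equation}
Let $s=\max(k-1,0)$. To the two components of $y$ we attach a modulation $\sigma$ and a weight $m$:
\begin{align*}
\sigma&=\tau+|\xi|^2, & m&=\omega^{3/5}\la\xi\ra^s\la|\tau|-|\xi|\ra^{(k-s)/2} &&\text{for }u,\\
\sigma&=\tau+|\xi|, & m&=\omega^{1/3}\la\xi\ra^l &&\text{for }v.
\end{align*}
For $T\ge1$ we put $\cL=\log(2+T)$ and $w_T=(T^{-1}+|\sigma|)^{1/r}(1+|\sigma|)^{1/p}$, and define
$$\|y\|_{X_T}=\|mw_T\widetilde y\|_{L^p_{\tau\xi}},\qquad \|F\|_{Y_T}=\Big\|\frac{mw_T}{T^{-1}+|\sigma|}\widetilde F\Big\|_{L^p_{\tau\xi}},$$
adding the contributions of the two components. The norms of $X_T$ are mutually equivalent and decrease as $T$ grows. Implicit constants never depend on $T$.

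A \emph{solution} is a function which satisfies \eqref{IE} and agrees on each compact time interval with an element of $X_1$. Here $\cN(y,y)$ is the limit of $\cN(P_Ry,P_Ry)$ as $R\to\infty$. This definition is local in time, and the limit exists in $Y_1$ by Lemma \ref{Lbil}.

We now state the results, beginning with the local one.

\begin{theorem}\label{T1}
Assume \eqref{A}. There is $r_0=r_0(k,l)>1$ such that the following holds for $1<r<r_0$. For every $y_0\in\widehat H^{k,r}\times\widehat H^{l,r}$ there are $T_0>0$, depending only on the norm of $y_0$, and a unique solution
$$y\in C^0([-T_0,T_0],\widehat H^{k,r}\times\widehat H^{l,r}).$$
The flow map is Lipschitz on bounded sets. The same is true with $Z$ in place of $\widehat H^{k,r}\times\widehat H^{l,r}$.
\end{theorem}

\noindent{\bf Remark:} The first two conditions in \eqref{A} are sharp for a smooth flow in the limit $r\to1$. Let $\widehat u_0=\widehat v_0$ be the characteristic function of $\{\lambda\le|\xi|\le2\lambda\}$, and let $t=c\lambda^{-2}$ with $c$ small. The phases in the quadratic Picard iterate are then small, so the Fourier transforms of its two components are $\gtrsim1$ and $\gtrsim\lambda$ in modulus for $\frac\lambda2\le|\xi|\le\lambda$. Letting $\lambda\to\infty$ we see that a $C^2$ flow map requires $l\ge l_c$ and $2k-l\ge2k_c-l_c$.

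\medskip
The main result is the following.

\begin{theorem}\label{T2}
Let $k,l,r$ be as in Theorem \ref{T1} and $1\le\nu<r$. For every $E>0$ there is $\epsilon>0$ such that, if
$$\|\la D\ra^ku_0\|_{L^\nu\cap L^r}+\|\la D\ra^lv_0\|_{L^\nu\cap L^r}\le E,\qquad\|u_0\|_{\widehat H^{k,r}}\le\epsilon,$$
then \eqref{IE} has a unique global solution $y\in C^0(\R,Z)$. Moreover there are $y_\pm\in Z$ with
$$\|y(t)-S(t)y_\pm\|_Z\lesssim(\log(2+|t|))^{-9}\qquad\text{for }\pm t\ge0 .$$
\end{theorem}

\begin{Cor}\label{C1}
For every $\delta>0$ there is $\nu_0>1$ such that for $1\le\nu<\nu_0$ and $E>0$ the following holds with some $\epsilon>0$.
\begin{enumerate}
\item[(a)] If $\|u_0\|_{H^{\frac12+\delta,\nu}}\le\epsilon$ and $\|v_0\|_{H^{\delta,\nu}}\le E$, the solution is global and scatters in the critical Sobolev space $H^{-1/2}\times H^{-1}$.
\item[(b)] If $\|u_0\|_{H^{2+\delta,\nu}}\le\epsilon$ and $\|v_0\|_{H^{1+\delta,\nu}}\le E$, the solution is global and scatters in the energy space $H^1\times L^2$.
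\end{enumerate}
\end{Cor}

\begin{proof}
We may assume $\delta\le1$. Take $(k,l)=(\frac12+\frac\delta2,\frac\delta2)$ in case (a) and $(k,l)=(2+\frac\delta4,1+\frac\delta2)$ in case (b). Choose $\nu_0=r<r_0$ with $2-\frac2r<\frac\delta2$. Then $\la D\ra^{-\delta/2}$ maps $L^\nu$ into $L^\nu\cap L^r$. The claim follows from the Hausdorff-Young inequality, Theorem \ref{T2} and \eqref{emb}.
\end{proof}

\noindent{\bf Remark:} For instance, $u_0$ and $v_0$ may be sums $\sum_jc_j\phi(x-x_j)$ of translates of a Schwartz function with summable coefficients, and $\epsilon$ does not depend on the centres $x_j$. We do not determine the best $\nu_0$, and we do not claim scattering for all small data in the energy space or in $Z$. For general $\|y_0\|_Z\le\epsilon$, Proposition \ref{Plin} and Lemma \ref{Lbil} give a contraction in $X_T$, and hence existence, up to the time $T=\exp(c\epsilon^{-1/5})$.

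\medskip
We close this section with the linear estimates.

\begin{prop}\label{Plin}
We have $X_T\subset C^0(\R,Z)$, and for $\chi\in C_0^\infty(\R)$
\begin{align}
\sup_t\|y(t)\|_Z&\lesssim\cL\|y\|_{X_T},\label{l1}\\
\|\chi(t/T)S(t)y_0\|_{X_T}&\lesssim\|y_0\|_Z,\qquad\|\chi(t/T)y\|_{X_T}\lesssim\|y\|_{X_T},\label{l2}\\
\Big\|\chi(t/T)\int_0^tS(t-t')F(t')\,dt'\Big\|_{X_T}&\lesssim\cL\|F\|_{Y_T}.\label{l3}
\end{align}
\end{prop}

\begin{proof}
Fix $\xi$ and let $m_0$ be the value of $m$ at $\sigma=0$. It is comparable to the weight in $Z$. We use
\begin{equation}\label{w}
(mw_T)(\tau)\lesssim\la T(\tau-\tau')\ra^2(mw_T)(\tau'),\qquad\Big\|\frac{m_0}{mw_T}\Big\|_{L^r_\tau}\lesssim\cL .
\end{equation}
The first bound is clear, and so is the second on the set where $m\gtrsim m_0$. The remaining set occurs only for the Schr\"odinger component with $|\xi|\gg1$. There $|\tau|\ll|\xi|^2\sim w_T$, and since $(k-s)r<2$ its contribution to the $r$-th power of the norm is $\lesssim|\xi|^{2-2r}\le1$.

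H\"older's inequality and \eqref{w} give \eqref{l1}, and dominated convergence gives the continuity. The first bound in \eqref{w} implies \eqref{l2}. Finally, the Fourier transform of $\chi(t/T)\int_0^te^{it'\sigma'}dt'$ satisfies
$$\Big|\frac{T\widehat\chi(T(\sigma-\sigma'))-T\widehat\chi(T\sigma)}{\sigma'}\Big|\lesssim\frac{T\la T(\sigma-\sigma')\ra^{-5}+T\la T\sigma\ra^{-5}}{T^{-1}+|\sigma'|}.$$
Using \eqref{w} with Young's inequality for the first term and H\"older's inequality for the second, we obtain \eqref{l3}.
\end{proof}

\section{Estimates for the nonlinearities}

All quadratic terms involve two Schr\"odinger frequencies $z_j=(\tau_j,\xi_j)$, $j=1,2$, and a wave frequency $z_0=z_1-z_2$. Their modulations satisfy
\begin{equation}\label{res}
\sigma_1-\sigma_2-\sigma_0=\Phi:=|\xi_1|^2-|\xi_2|^2-|\xi_0| .
\end{equation}
If $\rho=|\xi_0|$ and $\varphi$ is the angle between $\xi_0$ and $\xi_j$, where $j=1$ or $j=2$, then
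\begin{equation}\label{polar}
\Phi=2\rho|\xi_j|\cos\varphi+(-1)^j\rho^2-\rho .
\end{equation}
For $\{a,b,c\}=\{0,1,2\}$ let
$$B_c(F_a,F_b)(z_c)=\int F_a(z_a)F_b(z_b)\,dz_a ,$$
where $z_b$ is determined by $z_0=z_1-z_2$. Up to constants and complex conjugation of the arguments, the Fourier transforms of $u\overline{u'}$, $vu$ and $\overline vu$ are given by $B_0$, $B_1$ and $B_2$.

We decompose into dyadic blocks $A_j$, on which
$$|\xi_j|\in[K_j,2K_j),\qquad T^{-1}+|\sigma_j|\in[L_j,2L_j),$$
and for $j=1,2$ also $\la|\tau_j|-|\xi_j|\ra\in[H_j,2H_j)$. The paraboloid and the cone separate at high frequencies, so that
\begin{equation}\label{sep}
\max(L_j,H_j)\gtrsim\la K_j\ra^2\qquad(j=1,2).
\end{equation}
Let $M_j$ be the size of $m$ on $A_j$. For a triple of blocks we define
\begin{gather*}
N=\max_j(2,K_j,K_j^{-1},L_j),\qquad V_c=\sup_{z_c\in A_c}|\{z_a\in A_a:z_b\in A_b\}|,\\
W_0=\frac{K_0M_0}{M_1M_2},\qquad W_1=\frac{M_1}{M_0M_2},\qquad W_2=\frac{M_2}{M_0M_1}.
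\end{gather*}
Note that $H_j\lesssim N^2$ and $N^{-C}\lesssim W_c\lesssim N^C$. We first estimate $B_c$ in $L^\infty$ with a gain in $N$, then in $L^4$ with a loss in $N$, and then interpolate. The exponent $r$ plays no role until Lemma \ref{Lbil}.

The first part of the next lemma is proved as in \cite[Section 4]{BHHT}.

\begin{lemma}\label{Lsub}
Let $\xi\in\R^2$, $\sigma\in\R$, $L>0$, and let $\Omega$ be the set of all $\zeta$ with $|\zeta|\in[K',2K')$, $|\xi-\zeta|\in[q,2q)$ and $\big||\zeta|^2\pm|\xi-\zeta|-\sigma\big|\le L$. Then
\begin{align}
|\Omega|&\lesssim L\,\frac{\min(q,K')}{\la K'\ra}\qquad\text{if }K'\ge1\text{ or }K'\le\tfrac18,\label{s1}\\
|\Omega|&\lesssim L\Big(\frac q{|\xi|}\Big)^{1/2}\log\Big(2+\frac{q^2}L\Big).\label{s2}
\end{align}
The lower bound on $|\xi-\zeta|$ is not needed for \eqref{s1}.
\end{lemma}

\begin{proof}
The gradient of $|\zeta|^2\pm|\xi-\zeta|$ is the sum of $2\zeta$ and a unit vector. Split $\Omega$ according to which coordinate of the longer of these two vectors is larger in modulus. Under the assumption of \eqref{s1} the corresponding partial derivative has modulus $\gtrsim\la K'\ra$, and the other coordinate of $\zeta$ ranges over an interval of length $\lesssim\min(q,K')$. This proves \eqref{s1}.

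For \eqref{s2} we use polar coordinates $(\rho,\varphi)$ for $\xi-\zeta$. On $\Omega$ we have
$$|G(\rho)-2|\xi|\cos\varphi|\le h:=L/q,\qquad G(\rho)=\rho\pm1+(|\xi|^2-\sigma)/\rho .$$
On $[q,2q]$ the function $G'$ is monotone, and either $G'\ge\frac12$ or $|G''|\gtrsim1/q$. Van der Corput's lemma gives
$$\Big|\int_q^{2q}e^{itG}d\rho\Big|\lesssim q\la qt\ra^{-1/2},\qquad\Big|\int_0^{2\pi}e^{2it|\xi|\cos\varphi}d\varphi\Big|\lesssim(|t||\xi|)^{-1/2}.$$
Majorizing $1_{[-h,h]}$ by a Fej\'er kernel we find
$$|\Omega|\lesssim qh\int_{|t|\le1/h}q\la qt\ra^{-1/2}(|t||\xi|)^{-1/2}dt ,$$
which is \eqref{s2}.
\end{proof}

\begin{lemma}\label{Linf}
There is $\theta=\theta(k,l)>0$ such that $W_cV_c\lesssim\cL N^{-\theta}L_aL_b$ for $c=0,1,2$.
\end{lemma}

\begin{proof}
Since $\la K_c\ra\lesssim\la K_a\ra\la K_b\ra$, we may replace $(k,l)$ by $(k-s,l-s)$. Thus we assume
$$\tfrac12<k\le1,\qquad0<l<2k-1 .$$
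Put $\Gamma=W_cV_c/(L_aL_b)$ and $N_1=\max_j(2,K_j,K_j^{-1})$. If $N\gg N_1^2$, then $\max(L_a,L_b)\sim N$ by \eqref{res}. Moreover $V_c\lesssim\min(L_a,L_b)N_1^2$ and $W_c\lesssim N_1^CN^{1/2}$, so that $\Gamma\lesssim N_1^CN^{-1/2}$. This settles the case where $N$ exceeds a large power of $N_1$. It remains to prove $\Gamma\lesssim\cL N_1^{-\theta}$ for some $\theta>0$.

We estimate $V_c$ as follows. Suppose that $\tau_a$ and $\tau_b$ lie within $h_a$ and $h_b$ of a cone or a paraboloid. For fixed $z_c$ and $\xi_a$, the variable $\tau_a$ then ranges over a set of measure $\lesssim\min(h_a,h_b)$, while $\xi_a$ is confined to a sublevel set of width $\lesssim\max(h_a,h_b)$.

\smallskip
\noindent{\bf Schr\"odinger output.} Let $\{b,c\}=\{1,2\}$. We write $K,H$ for $K_c,H_c$ and $K',L',H'$ for $K_b,L_b,H_b$, and we put $q=K_0$, $\mu=\min(q,K')$. Lemma \ref{Lsub} gives $V_c\lesssim L_0L'd$, where
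$$d=\frac\mu{\la K'\ra}\quad\text{if }K'\ge1\text{ or }K'\le\tfrac18,\qquad d=\cL\log N_1\,\Big(\frac qK\Big)^{1/2}\quad\text{otherwise}.$$
We claim that
\begin{equation}\label{imp}
V_c\lesssim L_0L'd\,(H'/H)^{1/2}\qquad\text{if }H'\ll H .
\end{equation}
By the triangle inequality $H\lesssim H'+L_0+\mu$, so there are two cases.

If $H\lesssim L_0$, then \eqref{sep} yields
$$V_c\lesssim\min(L',H')\mu^2\lesssim L'H'\mu^2\la K'\ra^{-2}\lesssim L'H'd,$$
and $H'\lesssim L_0(H'/H)^{1/2}$.

If $L_0\ll H\lesssim\mu$, then $K'\gg1$, and $L'\gtrsim K'^2$ by \eqref{sep}. Let $\zeta$ be, up to sign, the input frequency of size $\mu$, so that the other one has length $|\xi_c-\zeta|$. For some choice of signs
$$\big|\tau_c\pm|\zeta|\pm|\xi_c-\zeta|\big|\lesssim h:=\max(L_0,H')\ll H .$$
Suppose $K\gtrsim H$. For fixed $|\zeta|$ the cosine of the angle between $\zeta$ and $\xi_c$ lies in $O(1)$ intervals of length $\lesssim h/\min(K,\mu)\lesssim h/H$. Suppose instead $K\ll H$. Then $|\tau_c|\sim H$, so the two signs agree, and $|\zeta|+|\xi_c-\zeta|$ has radial derivative at least $1$. In both situations $\zeta$ lies in a set of area $\lesssim\mu^2(h/H)^{1/2}$. Hence
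$$V_c\lesssim\min(L_0,H')\mu^2(h/H)^{1/2}\le L_0\mu^2(H'/H)^{1/2}.$$
Since $\mu^2\lesssim L'd$, this proves \eqref{imp}.

As $k\le1$, we now have in all cases
$$\Gamma\lesssim d\,\la q\ra^{-l}\,\omega(K)^{3/5}\omega(K')^{-3/5}\omega(q)^{-1/3}.$$
The two largest of $q,K,K'$ are comparable. Therefore
$$\Gamma\lesssim\begin{cases}\omega(q)^{2/3}\omega(K)^{3/5}\max(q,K')^{-l}&\text{if }K'\ge1,\\
\cL\log N_1\;\omega(q)^{1/6}\omega(K)^{1/10}\la q\ra^{-l}&\text{if }\frac18<K'<1,\\
\min(q,K,K')^{2/5}\la q\ra^{-l}&\text{if }K'\le\frac18,\end{cases}$$
and each of these is $\lesssim\cL N_1^{-\theta}$.

\smallskip
\noindent{\bf Wave output.} Let $c=0$ and $q=K_0$. Denote the parameters of the two inputs by $K,L,H$ and $K',L',H'$, where $K\ge K'$. For fixed $\xi_0$ the function $\Phi$ is affine in $\xi_1$ with gradient $2\xi_0$. Hence
\begin{equation}\label{strip}
V_0\lesssim LL'K'/q .
\end{equation}
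If $K\lesssim1$, this gives $\Gamma\lesssim q^{1/3}K'^{2/5}K^{-3/5}\lesssim\min(q,K')^{2/15}$. For $K\gg1$ we show
\begin{equation}\label{Q}
Q:=\frac{qV_0}{LL'(HH')^{k/2}}\lesssim\omega(K')K^{1-2k}.
\end{equation}
This implies $\Gamma\lesssim\omega(q)^{1/3}\omega(K')^{2/5}K^{l+1-2k}$, which suffices. We use $q\lesssim K$, $k\le1$ and \eqref{sep}.

a. Let $H\gtrsim K^2$ and $H'\gtrsim\la K'\ra^2$. By \eqref{strip} we have $Q\lesssim K'\la K'\ra^{-k}K^{-k}$.

b. Let $H\ll K^2$ and $H'\gtrsim\la K'\ra^2$. Then $L\gtrsim K^2$ and $V_0\lesssim L'K'^2$, so that $Q\lesssim K'^2/K$. This is enough if $K'\le1$. If $K'\ge1$, then \eqref{s1} also gives $V_0\lesssim L'H$. Thus $V_0\lesssim L'H^{k/2}K'^{2-k}$ and $Q\lesssim K'^{2-2k}/K$.

c. Let $H\gtrsim K^2$ and $H'\ll\la K'\ra^2$. Then $K'\gg1$ and $L'\gtrsim K'^2$. By \eqref{s1} we have $V_0\lesssim LH'K'/K$, so that $Q\lesssim H'^{1-k/2}K'^{-1}K^{-k}\lesssim K'^{1-k}K^{-k}$.

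d. Let $H\ll K^2$ and $H'\ll\la K'\ra^2$. Then $K'\gg1$, $LL'\gtrsim K^2K'^2$ and $V_0\lesssim\min(H,H')K'^2$. Hence $Q\lesssim\min(H,H')^{1-k}/K$.

In each case \eqref{Q} follows.
\end{proof}

H\"older's inequality would turn Lemma \ref{Linf} into an $L^p$ estimate, but with a factor $T^{1/p}$ which we cannot afford. We avoid it by means of curvature. Any two of $\xi_0,\xi_1,\xi_2$ serve as coordinates on $\{\xi_0=\xi_1-\xi_2\}$, so a function on this set is the kernel of an operator from functions of $\xi_b$ to functions of $\xi_c$.

\begin{lemma}\label{Lrad}
Let $b\ne c$, $M\ge2$, $\sigma\in\R$ and $\psi\in C_0^\infty(\R\setminus\{0\})$. Let $\alpha$ be smooth with $|\nabla^j\alpha|\lesssim_jM^j$ for all $j\ge0$, and assume that on its support
$$|\xi_1|,|\xi_2|\le M,\qquad|\xi_0|\ge M^{-1},\qquad\big||\xi_0|^2-|\sigma|\big|\ge M^{-1}.$$
Then for $\lambda\ge1$ the operator $\cR_\lambda$ with kernel $\lambda\widehat\psi(\lambda(\Phi-\sigma))\alpha$ satisfies
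$$\|\cR_\lambda\|_{L^2\to L^2}\lesssim M^C\lambda^{-1/2}.$$
\end{lemma}

\begin{proof}
We follow the classical reduction to an oscillatory integral, cf. \cite[Chapter XI]{St}. Where $|\Phi-\sigma|\ge\frac1{4M}$ the kernel is $O(M^2/\lambda)$. So we may assume $|\Phi-\sigma|\le\frac1{2M}$ on the support of $\alpha$.

Write $(\xi,\eta)=(\xi_c,\xi_b)$. In the variables $X=(x,\xi)$ and $Y=(x',\eta)$ of $\R^3$ consider the phase $\Psi=xx'(\Phi-\sigma)$. Then $\det\nabla_X\nabla_Y\Psi=(xx')^2J$, where
$$J=\det\begin{pmatrix}\Phi-\sigma&\nabla_\eta\Phi\\ \nabla_\xi\Phi&\nabla_\xi\nabla_\eta\Phi\end{pmatrix}$$
does not depend on the order of $b$ and $c$.

If $(\xi,\eta)=(\xi_j,\xi_0)$, then \eqref{polar} gives $\nabla_\xi\Phi=2\eta$, $\nabla_\xi\nabla_\eta\Phi=2I$ and $\eta\cdot\nabla_\eta\Phi=\Phi+(-1)^j\rho^2$. Hence
$$J=-4(\sigma+(-1)^j\rho^2).$$
If $(\xi,\eta)=(\xi_1,\xi_2)$ and $e=\xi_0/\rho$, then $\nabla_\xi\Phi=2\xi_1-e$, $\nabla_\eta\Phi=e-2\xi_2$ and $\nabla_\xi\nabla_\eta\Phi=\rho^{-1}e^\perp\otimes e^\perp$. Hence
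$$J=\rho^{-1}(2\xi_1\cdot e-1)(2\xi_2\cdot e-1)=\rho^{-3}(\Phi^2-\rho^4).$$
In all cases $|J|\gtrsim M^{-C}$ on the support of $\alpha$.

Fix $0\ne\beta\in C_0^\infty(1,2)$ and let $U$ be the operator on $L^2(\R^3)$ with kernel $e^{-i\lambda\Psi}x\beta(x)\psi(xx')\alpha$. H\"ormander's theorem \cite{H} gives $\|U\|\lesssim M^C\lambda^{-3/2}$. To check the dependence on $M$, split the amplitude into $M^C$ pieces of diameter $M^{-C}$, on each of which $|\nabla_Y(\Psi(X,Y)-\Psi(X',Y))|\gtrsim M^{-C}|X-X'|$. For each piece, four integrations by parts bound the kernel of $UU^*$ by $M^C\la\lambda(X-X')\ra^{-4}$, and Schur's test applies.

Finally, for a large constant $C$ the operator $U$ maps $1_{[-C,C]}(x')f(\eta)$ to $\lambda^{-1}\beta(x)\cR_\lambda f(\xi)$. This proves the lemma.
\end{proof}

\begin{lemma}\label{L4}
If $F_a$ and $F_b$ are supported in $A_a$ and $A_b$, then
$$\|B_c(F_a,F_b)\|_{L^4(A_c)}\lesssim\cL N^C(L_aL_b)^{3/4}L_c^{1/4}\|F_a\|_{L^4}\|F_b\|_{L^4}.$$
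\end{lemma}

\begin{proof}
Let $F_a,F_b\ge0$ have norm $1$. By Lemma \ref{Linf} we have $V_c\lesssim\cL N^CL_aL_b$, and likewise for every permutation of the indices.

\noindent{\bf High modulation.} Assume $\max_jL_j\ge K_0^2/100$, so that the largest $L_j$ lies between $cN^{-2}$ and $N$. If it is $L_c$, H\"older's inequality gives the sufficient bound $V_c^{3/4}$. If it is $L_b$, we use
$$B_c(F_a,F_b)(z_c)^4\le\|F_a\|_{L^{4/3}}^4\int_{A_a}F_b(z_b)^4dz_a\le|A_a|^2\int_{A_a}F_b(z_b)^4dz_a .$$
Integration over $A_c$ bounds the norm by $|A_a|^{1/2}V_b^{1/4}\lesssim\cL N^CL_a^{3/4}L_c^{1/4}$, which again suffices. The case of $L_a$ is symmetric.

\noindent{\bf Low modulation.} Otherwise $\sigma=\sigma_1-\sigma_2-\sigma_0$ satisfies $|\sigma|\le K_0^2/8$. Choose a cutoff $\alpha\ge0$, supported in $|\xi_0|\ge K_0/2$ and equal to $1$ on the frequencies of the three blocks, to which Lemma \ref{Lrad} applies with $M\sim N^2$. Let $\cR$ be the operator with kernel $\delta(\Phi-\sigma)\alpha$, acting from $\xi_a$ or from $\xi_b$ to $\xi_c$.

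We have $\|\cR\|_{L^\infty\to L^\infty}\lesssim N^C$. For $c=0$ this holds because $\nabla_{\xi_1}\Phi=2\xi_0$. For $c=1,2$ it holds because $|\rho\,\partial_\rho\Phi|=|\sigma\pm\rho^2|\sim\rho^2$ on $\{\Phi=\sigma\}$, by \eqref{polar}.

A dyadic partition of unity in the Fourier representation of $\delta$ gives $\cR=\sum_{\lambda\ge1}\cR_\lambda$, where the first term has a bounded kernel and the others are as in Lemma \ref{Lrad}. Summing as in Bourgain \cite{B} we find for all sets $G,G'\subset\R^2$ of finite measure
$$\la\cR1_G,1_{G'}\ra\lesssim N^C\sum_\lambda\min\big(\lambda|G||G'|,\lambda^{-1/2}(|G||G'|)^{1/2}\big)\lesssim N^C(|G||G'|)^{2/3}.$$
Thus $\cR$ is of restricted weak type $(\frac32,3)$. Marcinkiewicz interpolation with the $L^\infty$ bound gives $\|\cR\|_{L^2\to L^4}\lesssim N^C$. By the Cauchy-Schwarz inequality, for $f_a,f_b\ge0$,
\begin{align*}
\Big\|\int\delta(\Phi-\sigma)\alpha f_a(\xi_a)f_b(\xi_b)\,d\xi_a\Big\|_{L^4}&\le\|\cR(f_a^2)\|_{L^4}^{1/2}\|\cR(f_b^2)\|_{L^4}^{1/2}\\
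&\lesssim N^C\|f_a\|_{L^4}\|f_b\|_{L^4}.
\end{align*}
We apply this for fixed $\sigma_0,\sigma_1,\sigma_2$. Integration in $\sigma_a$ and $\sigma_b$ with H\"older's inequality produces $(L_aL_b)^{3/4}$, and the $L^4$ norm in $\sigma_c$ produces $L_c^{1/4}$.
\end{proof}

We now combine the two endpoints.

\begin{lemma}\label{Lbil}
There is $r_0>1$ such that for $1<r<r_0$ and $T\ge1$ the triples of blocks with a given value of $N$ contribute at most
$$C\cL^4N^{-\theta/3}\|y\|_{X_T}\|y'\|_{X_T}$$
to $\|\cN(y,y')\|_{Y_T}$, even if $\widetilde y$ and $\widetilde{y'}$ are replaced by their absolute values. In particular
\begin{align}
\|\cN(y,y')\|_{Y_T}&\lesssim\cL^4\|y\|_{X_T}\|y'\|_{X_T},\label{b1}\\
\|\cN(y,y')-\cN(P_Ry,P_Ry')\|_{Y_T}&\lesssim\cL^4R^{-\theta/3}\|y\|_{X_T}\|y'\|_{X_T}.\label{b2}
\end{align}
\end{lemma}

\begin{proof}
On a triple of blocks $B_c$ maps $L^\infty\times L^\infty$ to $L^\infty$ with norm at most $V_c$. Bilinear interpolation between Lemma \ref{Linf} and Lemma \ref{L4} gives
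$$W_c\|B_c(F_a,F_b)\|_{L^p(A_c)}\lesssim\cL N^{-\theta+C/p}(L_aL_b)^{1/r}L_c^{1/p}\|F_a\|_{L^p}\|F_b\|_{L^p},$$
where $C$ does not depend on $p$. The weight of $X_T$ on $A_j$ is $\gtrsim M_jL_j^{1/r}$, and the weight of $Y_T$ on $A_c$ is $\lesssim M_cL_c^{-1/p}N^{1/p}$. For large $p$ each triple therefore contributes $\lesssim\cL N^{-\theta/2}\|y\|_{X_T}\|y'\|_{X_T}$. There are $\lesssim\cL^3(\log N)^8$ triples with a given $N$. Only triples with $N\gtrsim R$ occur in \eqref{b2}.
\end{proof}

\begin{Cor}\label{Cshort}
Let $\chi\in C_0^\infty(\R)$ and $1<r<r_0$, with $r_0$ sufficiently close to $1$. There is $\gamma>0$ such that for $0<T_0\le1$
$$\|\chi(t/T_0)\cN(y,y')\|_{Y_1}\lesssim T_0^\gamma\|y\|_{X_1}\|y'\|_{X_1}.$$
This also holds if $\omega$ is replaced by $1$ in the definition of the spaces.
\end{Cor}

\begin{proof}
Let $y$ and $y'$ have norm $1$, and let $F$ be the Fourier transform of $\cN(y,y')$. The weight of $Y_1$ is $m$, and $|\tau_c|\lesssim N^2$. So for small $\gamma$ Lemma \ref{Lbil} gives
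\begin{equation}\label{gain}
\|\la\tau\ra^{2\gamma}mF\|_{L^p}\lesssim1 .
\end{equation}

To obtain \eqref{gain} for $\omega=1$, we merge all frequencies $|\xi_j|<2$ into the block $K_j=1$. Now all $K_j,L_j\ge1$, and the proof of Lemma \ref{Linf} applies with two changes. For a Schr\"odinger output with $K'=1$ we take $d=1$, because $V_c\lesssim\min(L_0,L')$. For a wave output with $q=1$ the bound \eqref{strip} at the point $z_0$ has the additional factor $|\xi_0|^{-1}$, which is cancelled by the symbol of $D$. H\"older's inequality bounds the norm of $B_c$ on $L^p$ by $V_c^{1/r}$, and $W_cV_c^{1/r}\lesssim N^{C/p-\theta/r}(L_aL_b)^{1/r}$. Summation gives \eqref{gain} for large $p$.

For fixed $\xi$ the weight $m$ is a multiple of $h(\tau)=\la|\tau|-|\xi|\ra^\beta$ with $0\le\beta\le\frac12$, and $h(\tau)\lesssim h(\tau')+|\tau-\tau'|^\beta$. With $\chi_0(\tau)=T_0\widehat\chi(T_0\tau)$ we get
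$$h|\chi_0*F|\lesssim|\chi_0|*|hF|+(|\tau|^\beta|\chi_0|)*|F| .$$
Let $\frac1{p_1}=\frac1p+\gamma$ and $\frac1{p_2}=\frac1p+\gamma+\beta$. H\"older's inequality gives $\|hF\|_{L^{p_1}_\tau}+\|F\|_{L^{p_2}_\tau}\lesssim\|\la\tau\ra^{2\gamma}hF\|_{L^p_\tau}$, uniformly in $\xi$. Young's inequality now yields the factor $T_0^\gamma$ in both terms.
\end{proof}

The last estimate shows that a wave which was emitted long ago by an integrable source interacts only weakly with any other wave.

\begin{lemma}\label{Lold}
Let $1<r<r_0$ and $\chi\in C_0^\infty(\frac12,3)$. There are $\kappa,C_0>0$ with the following property. Let $2\le R\le T/4$ and
$$f=g+\int_0^RS(-t)G(t)\,dt\in Z,\qquad\Lambda=\|g\|_{L^1(\R^2)}+\|G\|_{L^1([0,R]\times\R^2)}.$$
Then $e=\chi(t/T)S(t)f$ satisfies
$$\|\cN(e,y)\|_{Y_T}+\|\cN(y,e)\|_{Y_T}\lesssim\big(\cL^4R^{-\theta/3}\|f\|_Z+R^{C_0}T^{-\kappa}\Lambda\big)\|y\|_{X_T}.$$
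\end{lemma}

\begin{proof}
Each term has the form $B_c(F_a,F_b)$, where $F_a$ comes from $e$ and $F_b$ from $y$. By Lemma \ref{Lbil} and \eqref{l2}, the triples with $N\gtrsim R$ are covered by the first term on the right. So we may insert the factor $\alpha=\phi_R(\xi_0)\phi_R(\xi_1)\phi_R(\xi_2)$ and restrict the output to $|\sigma_c|\le R$.

The norms are invariant under translations in space and time. By Minkowski's inequality it therefore suffices to prove the bound $R^CT^{-\kappa}\|y\|_{X_T}$ when $e$ is the free evolution of a Dirac mass at the origin, multiplied by $\psi(t/T)$. Here $\psi=\chi(\cdot+t_0/T)$ with $0\le t_0\le R$, so $\psi$ ranges over a bounded subset of $C_0^\infty(\frac14,3)$. Then $F_a=T\widehat\psi(\pm T\sigma_a)$. By \eqref{res}, after reflecting $\psi$ if necessary, we have to estimate
\begin{equation}\label{Kint}
\int\cK_\sigma F_b(\sigma_b,\cdot)\,d\sigma_b ,
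\end{equation}
where $\sigma=\pm\sigma_b\pm\sigma_c$ and $\cK_\sigma$ has the kernel $T\widehat\psi(T(\Phi-\sigma))\alpha$. We claim that
\begin{equation}\label{Kp}
\sup_\sigma\|\cK_\sigma\|_{L^p\to L^p}\lesssim R^CT^{-2\kappa}
\end{equation}
for some $\kappa>0$.

By \eqref{s2} and the argument for \eqref{strip}, both Schur integrals of the kernel are $\lesssim\cL R^C$. This bounds $\cK_\sigma$ on $L^\infty$, so it is enough to prove \eqref{Kp} on $L^2$. Let $0<\gamma<1$. We split $\alpha$ smoothly into a part where $|\rho^2-|\sigma||\ge\gamma^2$ and a part where $|\rho^2-|\sigma||\le2\gamma^2$. By Lemma \ref{Lrad} the first part has norm $\lesssim(R/\gamma)^CT^{-1/2}$.

We split the second part according to the size of $\Theta=|\xi_0\wedge\xi_1|=|\xi_0\wedge\xi_2|$, and show that on each piece one of the two Schur integrals is $\lesssim R^C\gamma$.

a. Let $\Theta\ge\gamma$. Fix $\xi_j$ with $j\in\{b,c\}\setminus\{0\}$ and use \eqref{polar}. Since $|\partial_\varphi\Phi|=2\Theta$, the integral in $\varphi$ is $\lesssim1/\gamma$. The integral of $\rho\,d\rho$ is $\lesssim\gamma^2$.

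b. Let $\Theta<\gamma$ and $0\in\{b,c\}$. Fix $\xi_0$. The other variable lies in a strip of width $2\gamma/\rho$ parallel to $\xi_0$, along which $\Phi$ has derivative $2\rho$. The integral is $\lesssim\gamma/\rho^2\lesssim R^2\gamma$.

c. Let $\Theta<\gamma$ and $\{b,c\}=\{1,2\}$. Fix $\xi_j$, where $j=2$ if $\sigma\ge0$ and $j=1$ if $\sigma<0$. By \eqref{polar}
$$\Big|\partial_\rho\frac{\Phi-\sigma}\rho\Big|=\Big|(-1)^j+\frac\sigma{\rho^2}\Big|\ge1 .$$
So the integral in $\rho$ is $\lesssim R^2$, while $\varphi$ is confined to a set of measure $\lesssim R^2\gamma$.

Altogether
$$\|\cK_\sigma\|_{L^2\to L^2}\lesssim(R/\gamma)^CT^{-1/2}+R^C(\cL\gamma)^{1/2}.$$
Choosing for $\gamma$ a small negative power of $T$ we obtain \eqref{Kp}.

On the support of $\phi_R$, H\"older's inequality gives $\|F_b\|_{L^1_\sigma L^p_\xi}\lesssim\cL R\|y\|_{X_T}$. Hence the $L^p_\xi$ norm of \eqref{Kint} is $\lesssim\cL R^CT^{-2\kappa}\|y\|_{X_T}$, uniformly in $\sigma_c$. The symbol of $D$, the weight of $Y_T$ and the integration over $|\sigma_c|\le R$ cost another factor $\cL R^C$. This completes the proof.
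\end{proof}

\section{Proof of the Theorems}

\begin{proof}[Proof of Theorem \ref{T1}]
Proposition \ref{Plin} and Corollary \ref{Cshort} hold both for $\omega=\min(1,|\xi|)$ and for $\omega=1$. In the latter case $Z$ becomes $\widehat H^{k,r}\times\widehat H^{l,r}$, so we treat both statements at once. Let $\chi\in C_0^\infty(-2,2)$ equal $1$ on $[-1,1]$. The map
$$y\mapsto\chi(t)S(t)y_0-i\chi(t)\int_0^tS(t-t')\chi(t'/T_0)\cN(y,y)(t')\,dt'$$
is a contraction on a ball of radius $C\|y_0\|_Z$ in $X_1$, provided that $T_0^\gamma\|y_0\|_Z\ll1$. Its fixed point solves \eqref{IE} on $[-T_0,T_0]$. It is a Lipschitz function of $y_0$ with values in $X_1\subset C^0(\R,Z)$.

For uniqueness let $y,y'\in X_1$ solve \eqref{IE} near $t=0$ with the same data. Let $w\in X_1$ be any function which agrees with $y-y'$ on $[0,T_0]$, where $T_0$ is now small. On this interval $y-y'$ is the Duhamel integral of $\chi(t/T_0)(\cN(w,y)+\cN(y',w))$. So it has an extension of norm $\lesssim T_0^\gamma(\|y\|_{X_1}+\|y'\|_{X_1})\|w\|_{X_1}$. Taking the infimum over $w$ we see that $y=y'$ on $[0,T_0]$. The same argument works backwards in time, so the set of times where two solutions agree is open and closed.
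\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Since $\overline{y(-t)}$ is again a solution, we only consider $t\ge0$. From now on constants may depend on $E$ and $\nu$.

\smallskip
\noindent{\bf Splitting of the data.} By the Hausdorff-Young inequality $\|y_0\|_Z\le E_1$, where $E_1$ depends only on $E$. For $R\ge2$ and any function $\phi$ we have
$$\|\phi1_{\{|\phi|>1/R\}}\|_{L^1}\le R^{\nu-1}\|\phi\|_{L^\nu}^\nu,\qquad\|\phi1_{\{|\phi|\le1/R\}}\|_{L^r}^r\le R^{\nu-r}\|\phi\|_{L^\nu}^\nu .$$
We apply this to $\la D\ra^ku_0$ and $\la D\ra^lv_0$. As Bessel potentials are bounded on $L^1$, we obtain
\begin{equation}\label{split}
y_0=g_R+h_R,\qquad\|g_R\|_{L^1}\lesssim R,\qquad\|h_R\|_Z\lesssim R^{\nu/r-1}.
\end{equation}

\smallskip
\noindent{\bf The induction.} Let $f(t)=S(-t)y(t)$, $I_0=[0,2]$ and $I_j=[2^j,2^{j+1}]$ for $j\ge1$. We prove the following statement for all $j\ge0$.
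\begin{itemize}
\item[$(S_j)$] The solution exists up to the time $2^{j+1}$. On $I_j$ it agrees with a function whose $X_{2^j}$ norm is at most $C_1$, and
$$\|f(t)-f(t')\|_Z\le(1+j)^{-10}\qquad\text{for }t,t'\in I_j .$$
\end{itemize}
Here $C_1=C(E_1+2)+1$, where $C$ is the constant in \eqref{l2} for the cutoffs in use. These statements imply that $f(t)$ converges in $Z$ at the asserted rate. Uniqueness is contained in Theorem \ref{T1}.

Let $j_0$ be a large integer. It will be fixed below, independently of $\epsilon$. The free wave $y^0=S(t)(0,v_0)$ is a global solution with $\|y^0(t)\|_Z\le E_1$. We apply the local theory in $Z$, including the Lipschitz dependence in $X_1$, on finitely many overlapping intervals and use a partition of unity in time. For small $\epsilon$ this shows that $y$ exists on $[0,2^{j_0}]$, and that $y-y^0$ agrees there with a function whose $X_1$ norm is at most $C(E,j_0)\epsilon$. Since $\|\cdot\|_{X_{2^j}}\le\|\cdot\|_{X_1}$, we obtain $(S_j)$ for all $j<j_0$, if $\epsilon$ is small in terms of $E$ and $j_0$.

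Now let $j\ge j_0$ and assume $(S_0),\dots,(S_{j-1})$. Put $T=2^j$, so that $\cL\sim j$ and $\|y(t)\|_Z\le E_1+2$ on $[0,T]$. Let $R=T^\eta$, where $0<\eta<\frac12$ is fixed with $(C_0+4)\eta<\kappa$. No constant below depends on $j$ or $j_0$.

\smallskip
\noindent{\bf The old and the recent part.} We write $f(T)=f'+f''$, where
\begin{align*}
f'&=g_R-i\int_0^RS(-t)\cN(P_Ry,P_Ry)\,dt,\\
f''&=h_R-i\int_0^RS(-t)\big(\cN(y,y)-\cN(P_Ry,P_Ry)\big)dt+f(T)-f(R).
\end{align*}
The interval $[0,R]$ is covered by at most $j$ of the earlier dyadic intervals, and on each of them $y$ agrees with a function whose $X_T$ norm is at most $C_1$. By \eqref{l1}, \eqref{l3} and \eqref{b2}, the integral in $f''$ has norm $\lesssim j^7R^{-\theta/3}$ in $Z$. With \eqref{split} and the induction hypothesis we get
\begin{equation}\label{rec}
\|f''\|_Z\lesssim R^{\nu/r-1}+j^7R^{-\theta/3}+\sum_{j'\ge\eta j-1}(1+j')^{-10}\lesssim j^{-9}.
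\end{equation}
In particular $\|f'\|_Z\lesssim1$.

By \eqref{emb} we have $\|P_Ry(t)\|_{L^2}\lesssim R$. The inequalities of Bernstein and Cauchy-Schwarz give
$$\|\cN(P_Ry,P_Ry)(t)\|_{L^1}\lesssim R\|P_Ry(t)\|_{L^2}^2\lesssim R^3 .$$
So Lemma \ref{Lold} applies to $f'$ with $\Lambda\lesssim R^4$.

Fix $\chi\in C_0^\infty(\frac12,3)$ equal to $1$ near $[1,2]$, and put $e'=\chi(t/T)S(t)f'$ and $e''=\chi(t/T)S(t)f''$. By \eqref{l2}, \eqref{rec} and the choice of $\eta$ there is $\eta'>0$ such that
\begin{equation}\label{old}
\begin{gathered}
\|e'\|_{X_T}\lesssim1,\qquad\|e''\|_{X_T}\lesssim j^{-9},\\
\|\cN(e',w)\|_{Y_T}+\|\cN(w,e')\|_{Y_T}\lesssim T^{-\eta'}\|w\|_{X_T}\quad\text{for all }w\in X_T .
\end{gathered}
\end{equation}

\smallskip
\noindent{\bf Continuation to $I_j$.} We look for the solution in the form $y_w=e'+e''+w$, where $w$ is a fixed point of
$$\mathcal Mw=-i\chi(t/T)\int_T^tS(t-t')\cN(y_w,y_w)(t')\,dt' .$$
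We expand
$$\cN(y_w,y_w)=\cN(e',y_w)+\cN(e''+w,e')+\cN(e''+w,e''+w).$$
The first two terms are estimated by \eqref{old} and the third by \eqref{b1}. Using \eqref{l3}, translated in time, we find for $\|w\|_{X_T},\|w'\|_{X_T}\le j^{-12}$
\begin{align*}
\|\mathcal Mw\|_{X_T}&\lesssim jT^{-\eta'}+j^5j^{-18}\lesssim j^{-13},\\
\|\mathcal Mw-\mathcal Mw'\|_{X_T}&\lesssim(jT^{-\eta'}+j^5j^{-9})\|w-w'\|_{X_T}.
\end{align*}
If $j_0$ is large, $\mathcal M$ is a contraction on this ball. For its fixed point $w$, the function $y_w$ solves the system near $I_j$ and equals $y(T)$ at the time $T$. By uniqueness it continues $y$.

Since $e'+e''=\chi(t/T)S(t)f(T)$, we have $\|y_w\|_{X_T}\le C_1$. Finally, \eqref{l1} gives
$$\sup_{t\in I_j}\|f(t)-f(T)\|_Z=\sup_{t\in I_j}\|w(t)\|_Z\lesssim j^{-11}.$$
For large $j_0$ this proves $(S_j)$. We fix such a $j_0$ and then choose $\epsilon$ as described above.
\end{proof}

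\end{document}
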